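# The critical logarithmic decay for absolutely continuous spectrum of Schrödinger operators with a long range potential

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider Schrödinger operators $-\Delta+V$ on $\mathbb R^d$ for which $V$ and $x\cdot\nabla V$ are $O(\ln^{-q}|x|)$. The Mourre estimate holds at all positive energies as soon as $q>0$, while classical Mourre theory gives absolute continuity for $q>1$. We show that the critical exponent is $1/3$. If $q>1/3$, the positive spectrum is purely absolutely continuous in every dimension $d\ge2$. If $q<1/3$ and $d\ge4$, there is a smooth potential for which it is purely singular continuous. The first result rests on an entropy estimate. For the second, the potential sorts waves according to their energy and reflects each one with weak Wigner–von Neumann potentials tuned to it.

## 1. Introduction

How slowly may a long range potential decay before the absolutely continuous (a.c.) spectrum of $H=-\Delta+V$ is lost? Lavine [La] proved that the positive spectrum is purely a.c. when $V\to0$ and $x\cdot\nabla V=O(|x|^{-\epsilon})$. Mourre's commutator method [Mo], in the form given in [ABG], replaces the power by $\ln^{-q}|x|$ with $q>1$ and provides a limiting absorption principle (LAP). See [BSa] for the lattice. Weighted Mourre theory allows one to add a Wigner–von Neumann potential [GJ], [Ma]. In that setting Golénia and Mandich [GM2] reached logarithmic decay on $\mathbb Z^d$, with $q>2$, and discussed how much of the logarithm is really needed.

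Much less decay suffices for the Mourre estimate itself. Consider the following assumption.

**Hypothesis (H):** $V\in C^1(\mathbb R^d)$ is real, and there is a bounded non-increasing function $g$, tending to $0$, such that
$$|V(x)|+|x\cdot\nabla V(x)|\le g(|x|).\tag{1.1}$$

If $A$ is the generator of dilations, then
$$[H,iA]=2H+B,\qquad B:=-2V-x\cdot\nabla V.$$
Under (H) the operator $B$ is relatively compact, so the Mourre estimate holds at every positive energy. We also have the Kato–Agmon–Simon theorem [Ka], [Ag], [Si], [RS, Theorem XIII.58]: *under* (H), *$H$ has no positive eigenvalue*. What remains undecided is the nature of the continuous spectrum. This gap is the subject of [GM1], where spectral measures are shown to be Rajchman under such one-commutator assumptions. To our knowledge, the published criteria that exclude singular continuous (s.c.) spectrum for the whole class (1.1) require $\int_1^\infty g(r)\,dr/r<\infty$.

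Our two results locate the threshold.

**Theorem 1.1.** *Let $d\ge2$ and let $V$ satisfy* (H) *with*
$$\int_1^\infty g(r)^3\,\frac{dr}{r}<\infty.\tag{1.2}$$
*Then the spectrum of $H$ in $(0,\infty)$ is purely absolutely continuous. The spectral density of every real $f\in C_c^\infty(\mathbb R^d)$ is locally in $L\log L$ on $(0,\infty)$.*

**Theorem 1.2.** *Let $d\ge4$, $0<q<1/3$ and $c_0>0$. There is $V\in C^\infty(\mathbb R^d)$ satisfying* (H) *with $g(r)=c_0\ln^{-q}(2+r)$ such that $H$ has no absolutely continuous spectrum. Hence $\sigma_{\rm sc}(H)=[0,\infty)$, and the spectrum in $(0,\infty)$ is purely singular continuous.*

For $g(r)=c_0\ln^{-q}(2+r)$ the picture is as follows.

| Exponent | Spectrum in $(0,\infty)$ | Reference |
|---|---|---|
| $q>1$ | purely a.c., with a LAP | [ABG] |
| $1/3<q\le1$ | purely a.c. | Theorem 1.1 |
| $0<q<1/3$, $d\ge4$ | can be purely s.c. | Theorem 1.2 |

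**Example 1.3.** Let $v,\phi$ be smooth real functions on the sphere and $\hat x=x/|x|$. Theorem 1.1 applies if $V\in C^1$ and, for large $|x|$,
$$V(x)=\Big(v(\hat x)+\frac{\sin(|x|\phi(\hat x))}{|x|}\Big)\ln^{-q}|x|,\qquad q>1/3.$$

**Remark 1.4.** By Theorem 1.2, a Schrödinger operator can satisfy the Mourre estimate at all positive energies, with its usual conjugate operator, and have no a.c. spectrum at all.

**Remark 1.5.** We do not decide the case $q=1/3$, nor whether Theorem 1.2 holds for $d=2,3$. Hypothesis (H) constrains only the radial derivative, and our example varies quickly in the angular directions. We make no claim on $\mathbb Z^d$.

In dimension one, Kiselev [Ki] constructed embedded s.c. spectrum for potentials decaying slightly more slowly than $1/x$. In higher dimensions, Becker and Yang [BY] recently disproved Simon's $L^2$ conjecture with lenses and strong reflecting barriers. Their barriers do not obey (1.1). We share with them the ideas of shaping a wave before reflecting it and of using compactly supported approximate solutions. The accumulation of weak reflections goes back to Pearson [P]; see [KLS] for the random version.

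Here is a heuristic for the exponent $3$. In the shell $|x|\sim r$, the potential reflects a resonant wave with probability at most $g^2$, and a resonance has width $1/r$ in the wave number. But the potential delays a wave by at most $gr$, so it cannot separate in space two wave numbers closer than $1/(gr)$. The probability $g^2$ must therefore be shared among $1/g$ resonances, which leaves $g^3$.

The proof of Theorem 1.1 turns this into a Plancherel estimate and inserts it in the classical Hardy–Stein identity for $p\ln p$. The proof of Theorem 1.2 builds a spectrometer that nearly attains the resolution $1/(gr)$ along a dense enough sequence of radii. Its components come from optics: Michelson's echelon, a Fourier lens and a phase conjugating mirror.

Sections 2 and 3 prove Theorem 1.1. Section 4 sets up the approximate solutions, Section 5 constructs the spectrometer and the mirrors, and Section 6 proves Theorem 1.2. Two elementary tools are placed in the appendices.

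Throughout, $r=|x|$, $n=d-1$, and $S$ is the unit sphere. Multiplication by $r^{n/2}$ transforms $-\Delta$ into $-\partial_r^2+r^{-2}L$, where $L=-\Delta_S+n(n-2)/4\ge-1/4$. Inner products are antilinear in the first entry.

## 2. Preliminary lemmas for the proof of Theorem 1.1

Assume (H). Fix a real $f\in C_c^\infty(\mathbb R^d)$ and a compact interval $J\subset(0,\infty)$. For $k\in J$ and $0<\eta\le\eta_0$, with $\eta_0$ small, set
$$\kappa=k+i\eta,\quad z=\kappa^2,\quad R=(H-z)^{-1},\quad u=Rf,$$
$$N^2=\|u\|^2+\eta^{-1},\qquad \tilde g=g(\eta^{-1/4})+\eta^{1/8}.$$
Constants do not depend on $\kappa$. We use freely that $\|R\|\le C/\eta$, $\|u\|_{H^2}\le CN$ and $1\le\eta^{1/2}N$. For fixed $\eta$ the function $u$ decays exponentially, which justifies the integrations by parts.

**Lemma 2.1.** *We have $\int_{r\le\eta^{-1/2}}|u|^2\le C\eta^{1/4}N^2$. Consequently*
$$\|Bu\|\le C\big(g(\eta^{-1/2})+\eta^{1/8}\big)N,\qquad \int g(r)|u|^2\le C\tilde gN^2.\tag{2.1}$$

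*Proof.* Let $v=r^{n/2}u$, viewed as a function of $r$ with values in $L^2(S)$. With $E=\operatorname{Re}z$, put
$$F(r)=\|v'\|^2+\langle v,(E-V-r^{-2}L)v\rangle,\qquad \mathcal E(r)=\|v'\|^2+\|v\|^2.$$
Let $0\le h'\le h/r$. Beyond the support of $f$, the equation gives
$$(hF)'\ge h'\big(\|v'\|^2+E\|v\|^2\big)-C\frac hr\,(g+r^{-2})\|v\|^2-C\eta h\,\mathcal E.\tag{2.2}$$
Indeed, the angular term $(2h/r-h')r^{-2}\langle v,Lv\rangle$ is at least $-hr^{-3}\|v\|^2/2$.

Take $h=\min(r,1/\eta)^{1/2}$. If $R_0$ is large, the first term on the right absorbs the second for $R_0\le r\le1/\eta$. The remaining errors have integral $O(\eta^{1/2}N^2)$. Integrate from a suitable point of $[R_0,R_0+1]$ to infinity. With $X=\|u\|_{H^1(r\le R_0+1)}$ we get
$$\int_{R_0+1}^{1/\eta}r^{-1/2}\mathcal E\,dr\le C\eta^{1/2}N^2+CX^2.\tag{2.3}$$
It suffices to show that $X^2\le C\eta^{1/2}N^2$.

Suppose that $\eta^{1/2}N^2/X^2\to0$ along a sequence. Then $\eta\to0$ and $X\to\infty$. By (2.3) and elliptic regularity, a subsequence of $u/X$ converges in $H^1_{\rm loc}$ to a nonzero solution of $Hu=k^2u$, with $k\in J$ and $\int^\infty r^{-1/2}\mathcal E<\infty$. For this solution (2.2) holds with $\eta=0$. The choice $h=r^{1/2}$ shows that $r^{1/2}F$ is eventually non-decreasing. As $F\le C\mathcal E$, this forces $F\le0$ for large $r$. The choice $h=r$ then gives $\int^\infty\mathcal E<\infty$, contradicting the Kato–Agmon–Simon theorem. ∎

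**Lemma 2.2.** *We have*
$$2z\int u^2=-\int Bu^2+O(N),\tag{2.4}$$
$$\|(\partial_\kappa-ir)u\|\le C\tilde gN/\eta.\tag{2.5}$$

*Proof.* Let $D=x\cdot\nabla$ and $f_1=Df+2f$. Since $[H,D]=2H+B$,
$$Du=2zRu+RBu+Rf_1.\tag{2.6}$$
Multiply by $f$ and integrate. As $\int f\,R\psi=\int u\psi$, this gives (2.4).

Next, $(H-z)(r^2u)=r^2f-4Du-2du$ and $\partial_\kappa^2u=2Ru+8zR^2u$. Together with (2.6),
$$e:=(\partial_\kappa^2+r^2)u=-4R^2Bu-4R^2f_1+R(r^2f)+(2-2d)Ru.$$
By (2.1), $\|e\|\le C\eta^{-2}(g(\eta^{-1/2})+\eta^{1/8})N$.

The function $w=(\partial_\kappa-ir)u$ satisfies $(\partial_\kappa+ir)w=e$. On the vertical line $\kappa=k+is$ this reads $\partial_s(e^{-rs}w)=ie^{-rs}e$. Hence
$$\|w(k+i\eta)\|\le\|w(k+i\eta_0)\|+\int_\eta^{\eta_0}\|e(k+is)\|\,ds.$$
The first term is bounded. The resolvent identity gives $N(k+is)\le CN(k+i\eta)$ for $s\ge\eta$. Splitting the integral at $s=\eta^{1/2}$ yields (2.5). ∎

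Write $\|\cdot\|_r$ for the $L^2$ norm on the sphere of radius $r$.

**Lemma 2.3.** *We have $\|u\|_r\le C\eta^{1/2}N+\nu(r)$, where $\int_0^\infty\nu^2\,dr\le C\tilde gN^2$.*

*Proof.* By (2.4) and (2.1), $|\int u^2|\le C\tilde gN^2$. The resolvent identity therefore gives
$$\langle u,\partial_\kappa u\rangle=\frac{2\kappa}{z-\bar z}\Big(\int u^2-\|u\|^2\Big)=\frac{i}{2\eta}\|u\|^2+O(\tilde gN^2/\eta).$$
Comparing with (2.5), we find $2\eta\int r|u|^2=\|u\|^2+O(\tilde gN^2)$.

Now use the flux identity
$$\operatorname{div}\operatorname{Im}(\bar u\nabla u)=-2k\eta|u|^2-\operatorname{Im}(\bar uf).\tag{2.7}$$
Integrating it against $r$ gives $\operatorname{Im}\int\bar u\,\partial_ru=k\|u\|^2+O(\tilde gN^2)$. Also $\|\nabla u\|^2=k^2\|u\|^2+O(\tilde gN^2)$, by the equation and (2.1). Thus
$$\|(\nabla-ik\hat x)u\|^2=\|\nabla u\|^2+k^2\|u\|^2-2k\operatorname{Im}\int\bar u\,\partial_ru\le C\tilde gN^2.$$
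For $r$ beyond the support of $f$, integrate (2.7) over the exterior of the ball of radius $r$:
$$k\|u\|_r^2\le2k\eta N^2+\|u\|_r\,\|(\partial_r-ik)u\|_r.$$
For these $r$ take $\nu(r)=C\|(\partial_r-ik)u\|_r$. For the others take $\nu(r)=\|u\|_r$ and apply Lemma 2.1. ∎

## 3. Proof of Theorem 1.1

Let $M(z)=\langle f,Rf\rangle$, so that $M'(z)=\int u^2$. The lemmas of Section 2 also hold on a neighbourhood of $J$.

**Claim.** *For fixed $\eta$,*
$$\int_J\frac{|M'(z)|^2}{N^2}\,dk\le C\,\frac{\tilde g^3}{\eta}.\tag{3.1}$$

*Proof of the claim.* Consider a window $W=[k_0,k_0+\eta/\tilde g]$ and put $v_k=e^{-ikr}u$. By (2.5), $\|\partial_kv_k\|\le CN/|W|$. By Gronwall's lemma, $N$ is comparable on $W$ to its value $N_0$ at $k_0$.

Let $B_1=B\,1_{r\ge\eta^{-1/2}}$, so that $|B_1|\le2\tilde g$. By (2.4) and Lemma 2.1,
$$|M'(z)|\le C|\Phi(k)|+C\tilde g^2N^2,$$
where
$$\Phi(k)=\int_0^\infty e^{2ikr}\beta_k(r)\,dr,\qquad\beta_k(r)=\int_{|x|=r}B_1v_k^2.$$

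Suppose that a function $\beta$ satisfies $|\beta(r)|\le C\tilde g\|u\|_r\|\psi\|_r$ for some $\psi\in L^2$, where $u$ is taken at any point of $W$. By Lemma 2.3, $\beta$ is the sum of a function of $L^2$ norm at most $C\tilde g\eta^{1/2}N_0\|\psi\|$ and a function of $L^1$ norm at most $C\tilde g^{3/2}N_0\|\psi\|$. Since $\tilde g\eta^{1/2}=\tilde g^{3/2}|W|^{1/2}$, Plancherel's theorem gives
$$\Big\|\int_0^\infty e^{2ikr}\beta(r)\,dr\Big\|_{L^2(W,dk)}\le C\tilde g^{3/2}|W|^{1/2}N_0\|\psi\|.$$
Write $\beta_k=\beta_{k_0}+\int_{k_0}^k\partial_{k'}\beta_{k'}\,dk'$. Apply the last estimate to $\beta_{k_0}$ with $\psi=v_{k_0}$, and to $\partial_{k'}\beta_{k'}$ with $\psi=\partial_{k'}v_{k'}$. Minkowski's inequality yields $\int_W|\Phi|^2\le C\tilde g^3|W|N_0^4$. Therefore
$$\int_W|M'|^2N^{-2}\,dk\le C\tilde g^3\int_WN^2\,dk.$$
Sum over windows covering $J$, and use that $\int N^2dk\le C/\eta$ by the spectral theorem. This proves the claim.

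The function $p=1+\operatorname{Im}M(\kappa^2)=1+2k\eta\|u\|^2$ is harmonic in $(k,\eta)$ and comparable to $\eta N^2$. Moreover $|\nabla p|\le C|M'|$. By (3.1) and (1.2),
$$\int_0^{\eta_0}\!\!\int_J\frac{|\nabla p|^2}{p}\,dk\,\eta\,d\eta\le C\int_0^{\eta_0}\tilde g^3\,\frac{d\eta}\eta<\infty.$$
Let $0\le\varphi\in C_c^\infty(J)$ and $\mathcal S(\eta)=\int\varphi\,p\ln p\,dk$. Since $\Delta(p\ln p)=|\nabla p|^2/p$,
$$\mathcal S''(\eta)=\int\varphi\,\frac{|\nabla p|^2}{p}\,dk-\int\varphi''\,p\ln p\,dk.$$
The last integral is $O(|\ln\eta|)$, because $\int_Jp\,dk\le C$ and $1\le p\le C/\eta$. Hence $\int_0^{\eta_0}\eta|\mathcal S''|\,d\eta<\infty$, and $\mathcal S$ is bounded by Taylor's formula.

Thus the functions $p(\cdot,\eta)$ are locally bounded in $L\log L$, and in particular uniformly integrable. As $\eta\downarrow0$, the measure $(p-1)\,dk$ converges weakly to $\pi/(2k)$ times the spectral measure of $f$, written in the variable $k=\sqrt E$. That measure is therefore a.c. on the interior of $J$, with density locally in $L\log L$. The functions $f$ form a total set, and the theorem follows. ∎

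## 4. Basics on approximate solutions

From now on $d\ge4$ and $g(r)=c_0\ln^{-q}(2+r)$ with $0<q<1/3$. A smooth real potential satisfying (1.1) is called *admissible*. Let $K=\operatorname{sgn}(H)|H|^{1/2}$, and let $\mu_f^V$ be the spectral measure of $f$ for $K$. Functions on $\mathbb R^d$ are multiplied by $r^{n/2}$ without change of notation.

### 4.1. The data

Fix a compact interval $J\subset(0,\infty)$. Let $I\subset J$ be a short interval, with concentric open dilates $2I$ and $3I$. Let $f\in C_c^\infty$ be real, and let $V_0\in C_c^\infty$ be admissible. **Constants $C$ depend only on $d,q,c_0,J$**, and not on $I,f,V_0$.

We use standard facts of scattering theory for compactly supported potentials [Y]. The outgoing solution $u^0_k=(-\Delta+V_0-k^2-i0)^{-1}f$ satisfies
$$u_k^0=e^{ikr}\big(\Omega_k(\theta)+O(1/r)\big),\qquad d\mu_f^{V_0}(k)=\tfrac2\pi k^2\|\Omega_k\|^2_{L^2(S)}\,dk.\tag{4.1}$$
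Here $\Omega$ is smooth in $k>0$ and $\theta\in S$. The bound on the remainder, whose constant depends on the data, survives differentiation in $r$ and $k$. Put
$$\mathsf a(k)=(1+\|\Omega_k\|)\,1_{2I}(k).$$
Then
$$\|\mathsf a\|_2^2\le C\big(\mu_f^{V_0}(2I)+|I|\big).\tag{4.2}$$

### 4.2. Residuals

The *residual* of a family $u(k)$ is $(H-k^2)u(k)$. Let $e(k)$ be a family, smooth in $k$, supported in a shell $\rho\le r\le10\rho$. We say that $e$ has *size* $(\nu,\nu')$ if, for all $r$ and $k$,
$$\|e\|_{L^2(S)}\le\nu\,\mathsf a(k)/\rho,\qquad\|\partial_ke\|_{L^2(S)}\le\nu'\,\mathsf a(k).$$
Appendix A defines a vector $\mathcal De$, obtained by substituting the operator $K$ for $k$. By Lemma A.1,
$$\|\mathcal De\|+\|\mathcal D\bar e\|\le C(\nu\nu')^{1/2}\|\mathsf a\|_2.\tag{4.3}$$
We call $(\nu\nu')^{1/2}$ the *cost* of $e$.

To *glue* $u^{(1)}$ and $u^{(2)}$ across a shell $r\asymp\rho$ of width comparable to $\rho$, on which $V=0$, we form $(1-\vartheta)u^{(1)}+\vartheta u^{(2)}$, where $\vartheta(r)$ is a smooth step. The residual is the corresponding combination of the two residuals, plus
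$$-(2\vartheta'\partial_r+\vartheta'')\big(u^{(2)}-u^{(1)}\big).$$
Suppose that $u^{(2)}-u^{(1)}=e^{\pm ikr}w(\theta;k)$, with $\|w\|\le\nu\mathsf a$, $\|\partial_kw\|\le\nu'\rho\,\mathsf a$ and $\nu\le\nu'$. Then this extra term has size $(C\nu,C\nu')$.

## 5. Preliminary lemmas for the proof of Theorem 1.2

### 5.1. Scales and states

Two large exponents $P$ and $P'$, depending only on $d$, will be fixed in the proof of Lemma 5.1. Let $m_0$ be a large integer and assume $|I|\le m_0^{-P'}$. Let $r_{m_0}$ be large, depending on $m_0,I,f,V_0$. Define
$$r_{m+1}=m^{40}r_m,\qquad g_m=g(r_m),\qquad\sigma_m=m^Pr_m^{-1/2},$$
$$\delta_{m_0}=m_0^{-P'},\qquad\delta_{m+1}=\max\Big(m^{-50}\delta_m,\ \frac{\ln^3m}{r_mg_m}\Big).$$
For all $m\ge m_0$ we then have
$$r_m\ge m^{4P'},\qquad\delta_m\le m^{-P'},\qquad\tfrac12m^{-20n}\le\sigma_{m+n}/\sigma_m\le2m^{-20n}.\tag{5.1}$$
The second entry of the maximum decreases by a factor of about $m^{40}$ at each step, and the first by $m^{50}$. So for all sufficiently large $m$,
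$$\delta_{m+1}=\frac{\ln^3m}{r_mg_m},\qquad\ln r_m\le41\,m\ln m.\tag{5.2}$$

Project each open hemisphere stereographically onto the unit ball of $\mathbb R^n$, and absorb the square root of the density in the functions. Then $L=-h(\theta)\Delta_\theta$ plus a first order operator with smooth real coefficients, and $1/4\le h\le1$.

A *box of generation $m$* is a product of intervals inside one of the two balls. Its $l$-th side has length $\sigma_j$, where $m\le j<m+n$ and $j\equiv l\pmod n$. The coordinate with side $\sigma_m$ is called *active*.

Let $0\le\chi_m\le1$ be smooth, equal to $1$ for $|y|\le\frac12-2m^{-8}$ and to $0$ for $|y|\ge\frac12-m^{-8}$, with $|\chi_m^{(j)}|\le C_jm^{8j}$. For a box $Q$ of generation $m$, let $\chi_Q$ be $|Q|^{-1/2}$ times the product of the copies of $\chi_m$ rescaled to the sides of $Q$. Thus $\|\chi_Q-|Q|^{-1/2}1_Q\|\le Cm^{-4}$.

A *state of generation $m$* is a finite sum
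$$u_m=e^{ikr}\sum_Qa_Q(k)\chi_Q(\theta)$$
over disjoint boxes of generation $m$. Each amplitude $a_Q$ is smooth and supported in $2I\cap\{|k-k_Q|\le\delta_m\}$ for some number $k_Q$. Boxes with $a_Q\equiv0$ are discarded. We write $a^{(m)}=(a_Q)_Q\in\ell^2$. Our states will satisfy
$$\|a^{(m)}\|\le C\mathsf a,\qquad\|\partial_ka^{(m)}\|\le Cr_{m-1}\mathsf a.\tag{5.3}$$

### 5.2. One stage of the spectrometer

In a state of generation $m$, the position on the sphere determines $k$ up to $\delta_m$. The next lemma improves this to $\delta_{m+1}$.

**Lemma 5.1.** *Let $u_m$ be a state of generation $m\ge m_0$. There are a state $u_{m+1}$ of generation $m+1$, an admissible potential supported in $r_m<r<6r_m$, and a family $u$ on $r_m\le r\le7r_m$, with the following properties.*

1. *$u=u_m$ near $r=r_m$, and $u=u_{m+1}$ near $r=7r_m$.*
2. *Each new amplitude is an old amplitude times a smooth non-negative function of $k$. Moreover*
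$$\|a^{(m+1)}\|\le(1+Cm^{-8})\|a^{(m)}\|,$$
$$\|\partial_ka^{(m+1)}\|\le(1+Cm^{-8})\|\partial_ka^{(m)}\|+Cr_m\|a^{(m)}\|.$$
3. *If (5.3) holds, the residual of $u$ has size $(Cm^{-4},C)$.*

By property 2, the bounds (5.3) propagate from one generation to all later ones, with a uniform constant.

*Proof.* All functions and potentials will be supported inside the boxes, so we work in one box $Q$. Let $y\in(-\frac12,\frac12)$ be the active coordinate, centred and divided by $\sigma_m$. Write $\chi_Q=\sigma_m^{-1/2}\chi_m(y)\chi^\perp$. Set
$$s=r/r_m,\quad\Lambda=\ln m,\quad\tau=\Lambda/\delta_{m+1},\quad\zeta=\tau(k-k_Q),\quad\mathcal N=r_m\sigma_m^2=m^{2P},$$
$$\zeta_m=m^{50}\Lambda,\quad\lambda=\frac1{20\zeta_m},\quad Z=y/\lambda,\quad\gamma(Z)=\pi^{-1/4}e^{-Z^2/2}.$$
On the support of $a_Q$ we have $|\zeta|\le\zeta_m$. Also $\tau\Lambda\le r_mg_m/\Lambda$.

We look for $u$ in the form $a_Q(k)e^{ikr}\sigma_m^{-1/2}W(s,y;k)\chi^\perp$. Up to errors $O(m^{-4})$ in $L^2(dy)$, Steps 1–3 will perform the transformations
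$$\chi_m(y)\ \to\ \lambda^{-1/2}\gamma(Z)\ \to\ \lambda^{-1/2}e^{i\zeta Z}\gamma(Z)\ \to\ \lambda^{-1/2}\gamma(Z-\zeta).$$
Each potential below is understood to be multiplied by a smooth cutoff in the inactive variables, supported in the box and equal to $1$ on $\operatorname{supp}\chi^\perp$. In this proof an exponent $C$ is independent of $P$ and $P'$, while $C_P$ may depend on $P$.

*Step 0: reduction to one variable.* Let the potential be $r_m^{-1}\tilde V(s,y)$, and let $h_Q$ be the value of $h$ at the centre of $Q$. Then $r_me^{-ikr}(H-k^2)e^{ikr}$ acts on $W$ as
$$\mathcal P=-2ik_Q\partial_s-\frac{h_Q}{s^2\mathcal N}\partial_y^2+\tilde V,$$
up to two groups of terms.

- The first group comes from $k-k_Q$, from $\partial_r^2$, from $h-h_Q$, and from the lower order part of $L$. Suppose that $W$ and its derivatives of order at most two have norm at most $m^{C_P}$. By (5.1), these terms are $O(m^{C_P-P'})$.
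- The second group comes from second derivatives of $\chi^\perp$. It is $O(m^{C-2P})\|W\|$.

We use the following identity, which is checked by differentiation. Let $y=Y(s,z)$ be a family of increasing changes of variable with $Y(s,0)=0$. Define $\Theta$, $\tilde V$ and $\Phi$ by
$$(\partial_y\Theta)(s,Y)=\frac{k_Qs^2}{h_Q}\partial_sY,\qquad\Theta(s,0)=0,$$
$$\tilde V=-\mathcal N\Big(2k_Q\partial_s\Theta+\frac{h_Q}{s^2}(\partial_y\Theta)^2\Big)+\tilde V_1,\qquad\Phi(s,Y)=(\partial_zY)^{-1/2}\Psi(s,z).$$
Then
$$e^{-i\mathcal N\Theta}\mathcal P\big(e^{i\mathcal N\Theta}\Phi\big)=-2ik_Q(\partial_zY)^{-1/2}\partial_s\Psi-\frac{h_Q}{s^2\mathcal N}\partial_y^2\Phi+\tilde V_1\Phi.\tag{5.4}$$

*Step 1: reshaping, for $1\le s\le2$.* Let $\Gamma(Z)=\int_0^Z\gamma^2$. Let $\vartheta(s)$ be a smooth step, equal to $0$ near $1$ and to $1$ near $2$. For $|z|\le\frac12-\frac12m^{-8}$ take
$$Y=(1-\vartheta)z+\vartheta\lambda\,\Gamma^{-1}(z),\qquad\Psi=\chi_m(z),\qquad\tilde V_1=0,\qquad W=e^{i\mathcal N\Theta}\Phi.$$
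Cut off $\tilde V$ smoothly in $z$ outside $\operatorname{supp}\chi_m$. We have $\partial_zY\ge\lambda$, and the derivatives of $Y$ up to any fixed order are $O(m^C)$. By (5.4), $\|\mathcal PW\|\le m^{C-2P}$.

Initially $W=\chi_m$. At the end $W=\lambda^{-1/2}\gamma(Z)\chi_m(\Gamma(Z))$, which is within $Cm^{-4}$ of $\lambda^{-1/2}\gamma(Z)$.

*Step 2: the echelon, for $3\le s\le4$.* Fix $0\le b\in C_c^\infty(3,4)$ with $\int b=1$. For small real $v$ put
$$p_v(r,k)=\big(k^2-vb(r/r_m)\big)^{1/2},\qquad\Xi(k,v)=\int(p_v-k)\,dr.$$
Then $\Xi(k,0)=0$ and
$$-\partial_v\Xi\asymp r_m,\qquad\partial_v\partial_k\Xi\asymp r_m,\qquad|\partial_k^2\Xi|\le C|v|r_m.$$

Divide $\{|Z|\le\Lambda\}$ into equal intervals of length between $m^{-8}/(2\zeta_m)$ and $m^{-8}/\zeta_m$, with centres $Z_j$. First solve $\partial_k\Xi(k_Q,v)=\tau Z_j$, and then move $v$ by $O(1/r_m)$. This produces $v_j$ with
$$|v_j|\le Cg_m/\Lambda,\qquad\Xi(k_Q,v_j)\in2\pi\mathbb Z,\qquad\partial_k\Xi(k_Q,v_j)=\tau Z_j+O(1).$$
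Taylor's formula gives
$$\Xi(k,v_j)=\zeta Z_j+O(\delta_m\zeta_m\Lambda)\pmod{2\pi}.\tag{5.5}$$

Let $\chi^j$ be $\chi_m$ rescaled to the $j$-th interval. Let $0\le\tilde\chi^j\le1$ be smooth, supported in that interval, and equal to $1$ on $\operatorname{supp}\chi^j$. Take
$$V=b(s)\sum_jv_j\tilde\chi^j(Z),$$
$$W=\lambda^{-1/2}\gamma(Z)\sum_j\chi^j(Z)\Big(\frac k{p_{v_j}}\Big)^{1/2}\exp\Big(i\int_{3r_m}^r(p_{v_j}-k)\Big).$$
Here we compute the residual directly. The radial WKB error is $O(r_m^{-2})$, and the angular operator contributes $O(m^{C-2P}/r_m)$.

Initially $W$ is within $Cm^{-4}$ of $\lambda^{-1/2}\gamma(Z)$. On the $j$-th interval $|\zeta(Z-Z_j)|\le m^{-8}$. So by (5.5), $W$ ends within $Cm^{-4}$ of $\lambda^{-1/2}e^{i\zeta Z}\gamma(Z)$.

*Step 3: the lens, for $5\le s\le6$.* Fix $b,\tilde b\in C_c^\infty(5,6)$ with values in $[0,1]$, such that $b\not\equiv0$ and $\tilde b=1$ on $\operatorname{supp}b$. Put
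$$\lambda(s)=\lambda e^{-\varsigma b(s)},\qquad t(s)=\int_5^s\frac{h_Q\tilde b(s')}{2k_Qs'^2\mathcal N\lambda(s')^2}\,ds'.$$
For $\varsigma=0$ we have $t(6)=O(m^{C-2P})$. By continuity there is $0<\varsigma\le C\ln\mathcal N$ with $t(6)=\pi/4$. Apply (5.4) with $Y=\lambda(s)z$ and
$$\Psi=e^{-it(s)(-\partial_z^2+z^2-1)}\big(e^{i\zeta z}\gamma\big),\qquad\tilde V_1=\frac{h_Q\tilde b(s)}{s^2\mathcal N\lambda(s)^2}(z^2-1).$$
Everything cancels except a multiple of $(1-\tilde b)\partial_z^2\Psi$. It lives where $\lambda(s)=\lambda$, and it has norm $O(m^{C-2P})$.

The function $\Psi$ is a coherent state, with $|\Psi|=\gamma(z-\zeta\sin2t)$. If $|y|\ge1/4$, then $|z|\ge5\zeta_m$. So we may take $W=\chi_m(y)e^{i\mathcal N\Theta}\Phi$, and cut off $\tilde V$ outside $\operatorname{supp}\chi_m$, at the price of an error smaller than any power of $m^{-1}$.

At time $\pi/4$ the oscillator group is the Fourier transform. Hence $W$ goes from $\chi_m\lambda^{-1/2}e^{i\zeta Z}\gamma(Z)$ to $\chi_m\lambda^{-1/2}\gamma(Z-\zeta)$.

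*Step 4: the new boxes.* Cut the active side of $Q$ into intervals of length $\sigma_{m+n}$, discarding a remainder at one end. This gives boxes $Q'$ of generation $m+1$. In the variable $Z$ they have centres $Z_{Q'}$ and length
$$\Delta_m=\frac{\sigma_{m+n}}{\sigma_m\lambda}\le40\,m^{50-20n}\Lambda\le m^{-8}.$$
This is the only place where $n\ge3$ is used.

Let $\gamma_\Lambda$ be $\gamma$ multiplied by a smooth cutoff which is supported in $[-\Lambda,\Lambda]$ and equals $1$ on $[-\Lambda/2,\Lambda/2]$. Define
$$k_{Q'}=k_Q+Z_{Q'}/\tau,\qquad a_{Q'}(k)=\Delta_m^{1/2}\,\gamma_\Lambda\big(\tau(k_{Q'}-k)\big)\,a_Q(k).$$
Then $a_{Q'}$ is supported in $|k-k_{Q'}|\le\Lambda/\tau=\delta_{m+1}$. Property 2 follows by comparing Riemann sums with integrals, since $\tau\le r_m$. Since $\tau(k_{Q'}-k)=Z_{Q'}-\zeta$, the sum $e^{ikr}\sum_{Q'}a_{Q'}\chi_{Q'}$ is within $Cm^{-4}|a_Q|$ of the output of Step 3.

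*Step 5: conclusion.* In each step, $W$ is independent of $s$ near both ends. Extend it as a constant, and glue across $2\le s\le3$, $4\le s\le5$ and $6\le s\le7$. The second angular derivatives of these constant profiles contribute $O(m^{C-2P}/r_m)$ to the residual.

Choose $P$ so large that all terms $m^{C-2P}$ are at most $m^{-4}$. Then choose $P'$ so that the same holds for all terms $m^{C_P-P'}$.

The dependence on $k$ enters through $a_Q$, $e^{ikr}$, $\zeta$, $p_v$ and the factor $k-k_Q$. A derivative in $k$ therefore multiplies the bounds on the residual terms above by at most $Cr_m$. Likewise $\|\partial_kW\|\le Cr_m$. Together with Section 4.2, this proves property 3.

Finally, $|V|+r|\partial_rV|$ is at most $m^{C_P}/r_m\le r_m^{-1/2}$ in Steps 1 and 3, and at most $Cg_m/\ln m$ in Step 2. So $V$ is admissible when $m_0$ and $r_{m_0}$ are large. ∎

Between stages we take $V=0$ and let the state propagate unchanged. On a shell $r\asymp\rho\ge r_m$, the residual of $u_{m+1}$ is $r^{-2}Lu_{m+1}$. By (5.3) and the choice of $P$, it has size
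$$\big(Cm^{-4}r_m/\rho,\ Cm^{-4}r_m/\rho\big).\tag{5.6}$$

### 5.3. The mirrors

Fix $a>0$ with $3q+a<1$. Let $m$ be so large that (5.2) holds. Put
$$\ell_m=m^{-a}/\delta_{m+1},\qquad\varkappa_m=c\,g_m\ell_m/r_m,\qquad\Sigma_m=\lfloor r_m/\ell_m\rfloor\,\varkappa_m^2,$$
where $c>0$ is a small constant. By (5.2), $\Sigma_m\asymp g_m^3m^{-a}\ln^{-3}m$ and $g_m\ge C^{-1}(m\ln m)^{-q}$. Hence
$$\Sigma_m\to0,\qquad\sum_m\Sigma_m=\infty.\tag{5.7}$$
This is where $q<1/3$ is used.

For $1\le j\le r_m/\ell_m$, let $\rho_j=7r_m+(j-\frac12)\ell_m$ and let $\phi_j$ be any real number. Let $T_m(k)$ be the composition, in order of increasing $j$, of the real-linear maps
$$\alpha\mapsto\alpha\cosh\varkappa_m+\bar\alpha\,e^{i(\phi_j-2k\rho_j)}\sinh\varkappa_m.\tag{5.8}$$

**Lemma 5.2.** *Let $u_{m+1}$ satisfy (5.3). Assume that $a_Q=\omega_Q|a_Q|$ with unimodular constants $\omega_Q$. There are an admissible potential supported in $7r_m<r<8r_m$ and a family $u$ on $7r_m\le r\le9r_m$ such that, for all $\alpha\in\mathbb C$,*
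$$\operatorname{Re}(\alpha u)=\begin{cases}\operatorname{Re}(\alpha\,u_{m+1})&\text{near }r=7r_m,\\ \operatorname{Re}\big(T_m(k)\alpha\cdot u_{m+1}\big)&\text{near }r=9r_m.\end{cases}$$
*The residual of $u$ has size $(C\nu_m,C\nu_m)$, where $\nu_m=\Sigma_mm^{-a}+m^{-3}$.*

*Proof.* Write $\ell=\ell_m$ and $\varkappa=\varkappa_m$. Fix an integer $j_0\ge3/a$. Choose a real $b\in C_c^\infty(-\frac12,\frac12)$ with $\int b=1$ and $\int t^jb(t)\,dt=0$ for $1\le j<j_0$. In the box $Q$, take the Wigner–von Neumann type potential
$$V_Q(r)=2\operatorname{Re}\sum_j\frac{2ik_Q\varkappa}{\ell}\,b\Big(\frac{r-\rho_j}\ell\Big)\,\omega_Q^2e^{i\phi_j}e^{2ik_Q(r-\rho_j)},$$
multiplied by a smooth cutoff supported in $Q$ and equal to $1$ on $\operatorname{supp}\chi_Q$. Since $|V_Q|+|V_Q'|\le Ccg_m/r_m$, the potential is admissible for small $c$.

Let $\psi_Q$ solve $-\psi''+V_Q\psi=k^2\psi$ and equal $\omega_Qe^{ikr}$ near $7r_m$. Write $\psi_Q=\omega_QX_1e^{ikr}+\bar\omega_QX_2e^{-ikr}$, with variation of constants:
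$$X_1'=\frac{V_Q}{2ik}\big(X_1+\bar\omega_Q^2e^{-2ikr}X_2\big),\qquad X_2'=-\frac{V_Q}{2ik}\big(\omega_Q^2e^{2ikr}X_1+X_2\big).$$
We allow complex $k$ with $|k-k_Q|\le2\delta_{m+1}$ and $|\operatorname{Im}k|\le1/r_m$. All exponentials are then bounded. So are all transfer matrices, because $\int|V_Q|\le C$.

Consider the $j$-th bump. The terms oscillating with frequency $2k_Q$ or $2(k+k_Q)$ contribute $O(\varkappa/\ell)$, by an integration by parts. Replacing $k_Q/k$ by $1$ costs $O(\varkappa\delta_{m+1})$. Put $t=(r-\rho_j)/\ell$, $\xi=2(k-k_Q)\ell=O(m^{-a})$ and $w_j=e^{i(\phi_j-2k\rho_j)}$. What remains is
$$\frac{dX}{dt}=\varkappa\,b(t)\begin{pmatrix}0&w_je^{-i\xi t}\\ w_j^{-1}e^{i\xi t}&0\end{pmatrix}X.$$
For $\xi=0$ its transfer matrix is exactly
$$\begin{pmatrix}\cosh\varkappa&w_j\sinh\varkappa\\ w_j^{-1}\sinh\varkappa&\cosh\varkappa\end{pmatrix},\tag{5.9}$$
which does not depend on $Q$. For general $\xi$, the first term of the Dyson series changes by $O(\varkappa|\xi|^{j_0})$, thanks to the vanishing moments. The sum of the higher terms changes by $O(\varkappa^2|\xi|)$.

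Let $(t_1,t_2)$ be the first column of the product of the matrices (5.9). Summing the errors over $j$ gives
$$X(8r_m)=(t_1,t_2)+O(\nu_m).$$
For real $k$ in the support of $a_Q$, Cauchy's estimates bound the $k$-derivative of this error by $Cr_m\nu_m$. They also give $|\partial_k\psi_Q|\le Cr_m$.

Take $u=\sum_Q|a_Q|\chi_Q\psi_Q$ up to $r=8r_m$. Its residual comes only from $L$ and is bounded as in (5.6). Across $8r_m\le r\le9r_m$, glue it to $t_1u_{m+1}+t_2\bar u_{m+1}$. The extra term has size $(C\nu_m,C\nu_m)$. Finally,
$$\operatorname{Re}\big(\alpha(t_1u_{m+1}+t_2\bar u_{m+1})\big)=\operatorname{Re}\big((t_1\alpha+\bar t_2\bar\alpha)u_{m+1}\big),$$
and $t_1\alpha+\bar t_2\bar\alpha=T_m(k)\alpha$. ∎

## 6. Proof of Theorem 1.2

**Proposition 6.1.** *Let $J\subset(0,\infty)$ be a compact interval and $0<\epsilon<1$. There is $\delta>0$ with the following property. Let $I\subset J$ be an interval with $0<|I|\le\delta$, let $f\in C_c^\infty$ be real, and let $V_0$ be admissible and supported in $r<\rho_0$. Then there exist*

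- *a radius $\rho_1>\rho_0+1$,*
- *an admissible $V_1$, supported in $r<\rho_1$ and equal to $V_0$ for $r\le\rho_0$,*
- *a Borel set $G\subset I$ with $|I\setminus G|\le\epsilon|I|$,*

*such that every admissible $V$ equal to $V_1$ for $r\le\rho_1$ satisfies*
$$\mu_f^V(G)\le\epsilon\big(\mu_f^V(3I)+|I|\big).\tag{6.1}$$

It is essential that $\delta$ does not depend on $f$ and $V_0$.

*Proof.* The parameters are chosen in the following order. First come $\Sigma$ and $m_0$, which depend on $\epsilon$ and $J$. We set $\delta=m_0^{-P'}$. Then come $r_{m_0}$, $M_1$ and $M_2$, which depend on the data.

We take $r_{m_0}>4\rho_0$ so large that $f$ is supported in $r<r_{m_0}/4$ and that
$$\mu_f^{V_0}(2I)\le\mu_f^V(3I)+|I|\tag{6.2}$$
for every admissible $V$ equal to $V_0$ on $r\le r_{m_0}$. This is possible by strong resolvent convergence.

*The first state.* Let $0\le\varphi\le1$ be smooth, supported in $2I$ and equal to $1$ on $I$. Fill the two charts with a grid of boxes $Q$ of generation $m_0$, with centres $c_Q$. Let $k_Q$ be the centre of $I$, and put
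$$a_Q(k)=\varphi(k)|Q|^{1/2}\Omega_k(c_Q).$$
As $r_{m_0}\to\infty$, the boxes shrink and the uncovered area tends to zero. So for large $r_{m_0}$, (5.3) holds and
$$\Big\|\varphi\,\Omega_k-\sum_Qa_Q\chi_Q\Big\|\le Cm_0^{-4}\mathsf a.$$
Glue $\varphi u_k^0$ to $u_{m_0}$ across $r_{m_0}/2\le r\le r_{m_0}$. By (4.1), the residual in this shell has size $(Cm_0^{-4},C)$.

*The later states.* Apply Lemma 5.1 for $m=m_0,m_0+1,\dots,M_2$, with one modification at a very large index $M_1$.

Each amplitude of generation $M_1$ equals $\Omega_k(c_{Q_0})$ times a non-negative function, where $Q_0$ is the ancestor of its box $Q$ in generation $m_0$. Replace this factor by the constant $\Omega_{k_Q}(c_{Q_0})$. The relevant $k$ lie within $\delta_{M_1}$ of $k_Q$, and $\Omega$ is smooth. So for large $M_1$ the change has norm at most $M_1^{-4}\mathsf a$, and (5.3) persists. Glue the old state to the new one across $9r_{M_1-1}\le r\le10r_{M_1-1}$, at a cost $CM_1^{-2}$. From generation $M_1$ on, all amplitudes have constant phases.

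For $M_1\le m\le M_2$, insert the mirrors of Lemma 5.2. By (5.7) we can choose $M_2$ so that
$$\Sigma\le\sum_{m=M_1}^{M_2}\Sigma_m\le\Sigma+1.$$
Finally, glue the last state to $0$ across $9r_{M_2}\le r\le10r_{M_2}$. This produces a residual $e_*$ of size $(C,C)$.

Let $V_1$ be the sum of $V_0$ and all these potentials, and let $\rho_1=11r_{M_2}$. The supports are disjoint, so $V_1$ is admissible.

Denote by $e_i$ the residuals other than $e_*$, with the free regions split into dyadic shells. By Lemmas 5.1 and 5.2 and by (5.6), their total cost is at most
$$C\sum_{m\ge m_0}m^{-2}+C(\Sigma+1)M_1^{-a}\le C/m_0,\tag{6.3}$$
provided $M_1$ is large.

*The coefficients.* Number all the maps (5.8) consecutively from $1$ to $j_*$. Fix a real $\phi_*$ and put $\alpha_{j_*}=e^{i\phi_*}$. Define $\alpha_{j-1}(k)$ as the preimage of $\alpha_j(k)$ under the $j$-th map. These are smooth functions of $k$.

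Let $G$ be the set of $k\in I$ at which
$$|\operatorname{Re}\alpha_0|\ge\frac\epsilon2|\alpha_0|,\qquad\max_j|\alpha_j|\le e^{\Sigma^{2/3}}|\alpha_0|,\qquad|\alpha_{j_*}|\le e^{-\Sigma/4}|\alpha_0|.\tag{6.4}$$
If $\Sigma$ is large, depending only on $\epsilon$, then Lemma B.1 and Fubini's theorem provide phases $\phi_j,\phi_*$ for which $|I\setminus G|\le\epsilon|I|$. We fix such phases.

*The estimate.* On each radial zone, multiply the family constructed there by the coefficient $\alpha_j(k)$ in force at the beginning of the zone, and take the real part. By Lemma 5.2 the pieces match. We obtain a smooth family $U(k)\in H^2$, supported in $r<\rho_1$.

Let $V$ be as in the statement. Since $f$ and $V$ are real,
$$(H-k^2)U=(\operatorname{Re}\alpha_0)\varphi f+\sum_i\operatorname{Re}\big(\alpha_{j(i)}e_i\big)+\operatorname{Re}\big(\alpha_{j_*}e_*\big).$$
Apply $\mathcal D$. By Lemma A.1 the left side gives zero, and each coefficient becomes a function of $K$. Multiply the resulting identity by the bounded operator $(1_G/\operatorname{Re}\alpha_0)(K)$. Then (4.3), (6.3) and (6.4) give
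$$\mu_f^V(G)^{1/2}=\|1_G(K)f\|\le\frac C\epsilon\Big(\frac{e^{\Sigma^{2/3}}}{m_0}+e^{-\Sigma/4}\Big)\|\mathsf a\|_2.$$
Choose $\Sigma$ large, and then $m_0$ large. With (4.2) and (6.2), this proves (6.1). ∎

*Proof of Theorem 1.2.* Take a countable total set of real functions $f\in C_c^\infty$. Enumerate the triples $(f,J,\epsilon)$ with $J=[1/j,j]$, $\epsilon=1/l$ and integers $j,l\ge2$. Start from $V_0=0$.

For each triple in turn, partition $J$ into equal intervals $I$ of length at most $\delta$. Apply Proposition 6.1 to these intervals one after another, using the previous $V_1,\rho_1$ as the next $V_0,\rho_0$. The potentials stabilize on every ball and define an admissible $V$. All the estimates (6.1) hold for this $V$.

Fix a triple, and let $\mathcal G$ be the union of its sets $G$. The intervals $3I$ overlap at most three times, so
$$|J\setminus\mathcal G|\le\epsilon|J|,\qquad\mu_f^V(\mathcal G)\le\epsilon\big(3\|f\|^2+|J|\big).$$
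Letting $\epsilon\to0$, we see that the a.c. part of $\mu_f^V$ vanishes on $J$. Hence $H$ has no a.c. spectrum in $(0,\infty)$.

Since $V\to0$, we have $\sigma_{\rm ess}(H)=[0,\infty)$. There are no positive eigenvalues, by the Kato–Agmon–Simon theorem. The theorem follows. ∎

## Appendix A. Substituting an operator in a vector-valued function

The following is an elementary case of the theory of operator integrals. For $e\in C_c^1((0,\infty);L^2(\mathbb R^d))$ put
$$\hat e(t)=\int e^{-itk}e(k)\,dk,\qquad\mathcal De=\frac1{2\pi}\int e^{itK}\hat e(t)\,dt.$$

**Lemma A.1.** *With norms taken in $L^2(dk;L^2(\mathbb R^d))$ on the right side,*
$$\|\mathcal De\|^2\le\|e\|\,\|\partial_ke\|.$$
*For smooth scalar $c$ we have $\mathcal D(ce)=c(K)\mathcal De$. If $c\in C_c^\infty(0,\infty)$ and $f\in L^2$, then $\mathcal D(cf)=c(K)f$. If $U\in C_c^1((0,\infty);H^2)$, then $\mathcal D((H-k^2)U)=0$.*

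*Proof.* By the Cauchy–Schwarz inequality with weight $\lambda^2+t^2$ and Plancherel's theorem,
$$\|\mathcal De\|^2\le\tfrac12\big(\lambda\|e\|^2+\lambda^{-1}\|\partial_ke\|^2\big).$$
Optimize in $\lambda>0$. The formula $\mathcal D(cf)=c(K)f$ is Fourier inversion. It gives the other two identities for finite sums of such products, because $K^2=H$ on the spectral subspace $\{K>0\}$. The general case follows by density and the bound just proved. ∎

## Appendix B. Products of weak random reflections

**Lemma B.1.** *Let $0<\varkappa_j\le1$ for $1\le j\le j_*$, with $\Sigma\le\sum_j\varkappa_j^2\le\Sigma+1$. Let $\phi_*,\phi_1,\dots,\phi_{j_*}$ be independent and uniform on $[0,2\pi)$. Fix real numbers $k$ and $\rho_j$. Put $\alpha_{j_*}=e^{i\phi_*}$ and*
$$\alpha_{j-1}=\alpha_j\cosh\varkappa_j-\bar\alpha_j\,e^{i(\phi_j-2k\rho_j)}\sinh\varkappa_j,$$
*which is the inverse of the map (5.8). If $\Sigma$ is large, depending only on $\epsilon$, then (6.4) holds with probability at least $1-\epsilon$.*

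*Proof.* We have
$$\alpha_{j-1}/\alpha_j=\cosh\varkappa_j-e^{i\psi_j}\sinh\varkappa_j,\qquad\psi_j=\phi_j-2k\rho_j-2\arg\alpha_j.$$
The number $\alpha_j$ depends only on $\phi_*$ and on the $\phi_i$ with $i>j$. So the $\psi_j$ are uniform modulo $2\pi$, mutually independent, and independent of $\phi_*$. In particular $\arg\alpha_0$ is uniform, and the first condition in (6.4) fails with probability at most $\epsilon/2$.

The variables $X_j=\ln|\alpha_{j-1}/\alpha_j|$ are independent, and $|X_j|\le\varkappa_j$. By the mean value property, $\mathbb EX_j=\ln\cosh\varkappa_j\ge\varkappa_j^2/3$. Kolmogorov's inequality shows that, outside an event of probability at most $(\Sigma+1)\Sigma^{-4/3}$,
$$\ln|\alpha_0/\alpha_j|=\sum_{i\le j}X_i\ge\frac13\sum_{i\le j}\varkappa_i^2-\Sigma^{2/3}\qquad\text{for all }j.$$
For large $\Sigma$ this gives the other two conditions. ∎
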